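# The Lamb-Chaplygin dipole on the viscous time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the motion of the Lamb-Chaplygin dipole under the 2D Navier-Stokes equation up to time $\tau_0/\nu$, where $\tau_0>0$ does not depend on the viscosity $\nu$. During this time the dipole travels a distance of order $1/\nu$ and loses a fixed fraction of its energy and circulation. First, we construct a curve of Euler traveling waves that solves a streamline-averaged diffusion equation with a free, absorbing separatrix. This curve leaves the family of Lamb-Chaplygin dipoles immediately. Second, we prove that odd solutions which are non-negative in the upper half-plane and start near the dipole follow this curve. The error is linear in the initial distance, up to a positive power of $\nu$. The proof uses a time-dependent Lyapunov functional. Its viscous production is singular at the separatrix, and we cancel the singular part by testing the motion of the vortex region against the velocity potential of the outer flow.

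## 1. Introduction

### 1.1. 2D Navier-Stokes equation and Lamb-Chaplygin dipole

We study planar vorticities that are (O) odd in $x_2$ and (N) non-negative in $H=\{x_2>0\}$. The Navier-Stokes equation preserves both conditions and takes the form
$$\partial_t\omega+\nabla^\perp G\omega\cdot\nabla\omega=\nu\Delta\omega\ \text{ in }H,\qquad \omega=0\ \text{ on }\partial H. \tag{1.1}$$
Here $\nabla^\perp=(\partial_2,-\partial_1)$, and $G=(-\Delta)^{-1}$ is the Dirichlet Green operator of $H$. The impulse and the energy are $I[\omega]=\int x_2\omega$ and $E[\omega]=\frac12\int\omega G\omega$.

Data in $L^1\cap L^\infty$ generate a unique global solution, smooth for $t>0$ [7]. Its $L^p$ norms do not increase. If the impulse is finite, then
$$\tfrac{d}{dt}I[\omega]=0,\qquad \tfrac d{dt}E[\omega]=-\nu\|\omega\|_2^2,\qquad \tfrac d{dt}\|\omega\|_2^2=-2\nu\|\nabla\omega\|_2^2. \tag{1.2}$$

By a *dipole* we mean a Lipschitz, compactly supported function $\Omega$, even in $x_1$, such that
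$$\Omega=f(\Psi_+),\qquad \Psi=G\Omega-Wx_2,\qquad f(0)=0,\quad f'>0,\quad W>0 .$$
Then $\Omega(x-Wte_1)$ solves the Euler equation. We call $D=\{\Psi>0\}$ the cell and $\Sigma=\partial D\cap H$ the separatrix. The velocity in the moving frame is $U=\nabla^\perp\Psi$.

Let $c_L$ be the first positive zero of the Bessel function $J_1$. In polar coordinates $(\rho,\vartheta)$, the Lamb-Chaplygin dipole is
$$\Omega_L=c_L^2(\Psi_L)_+,\qquad \Psi_L=\begin{cases}-\dfrac{2J_1(c_L\rho)}{c_LJ_0(c_L)}\sin\vartheta,&\rho<1,\\[2mm] -(\rho-\rho^{-1})\sin\vartheta,&\rho\ge1.\end{cases}$$
It has speed $1$ and impulse $\pi$. The *Lamb family* $\mathcal L$ consists of all its positive multiples, dilations and horizontal translates.

### 1.2. Background on the Lamb-Chaplygin dipole

**1.2.1. Inviscid stability.** Abe and Choi [1] proved orbital stability of $\Omega_L$ under (O) and (N). Li, Song and Zhou [14] made this quantitative by means of a coercive Lyapunov functional, and they also proved spectral stability without symmetry. Numero and Ventura [17] then described the linearized dynamics, and Abe, Choi, Jeong and Qin [2] removed (N).

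For $\nu>0$, the functional of [14] increases by at most $O(\nu t)$. It therefore keeps the solution close to a translate of $\Omega_L$ while $t=o(1/\nu)$, but it does not identify the solution once viscosity has had a visible effect.

**1.2.2. Viscous dipoles.** Several formal theories address the times $t\sim1/\nu$. Swaters [19] predicted a Lamb dipole of fixed radius and decaying amplitude. Nielsen and Rasmussen [16] used a Lamb dipole of growing radius. Kizner, Khvoles and Kessler [12] combined a slow-time expansion with simulations and obtained slightly elliptical dipoles. Krasny and Xu [13] computed the solution with datum $\Omega_L$. They found that at high Reynolds number it loses circulation faster than the solution of the heat equation. Understanding slightly viscous traveling waves is raised as a problem in [3, §1.3.4].

The closest rigorous result known to us is that of Dolce and Gallay [8]. They follow a pair of opposite point vortices up to time $\nu^{-\sigma}$, for any $\sigma<1$. In that regime the cores remain small and far from the separatrix.

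### 1.3. Main results

#### 1.3.1. The adiabatic family

Let $\tau=\nu t$ be the slow time. Let $P\varphi$ denote the time average of a function $\varphi$ along the closed orbits of $U$.

**Theorem 1.1 (Adiabatic family).** *There are $\tau_0,c>0$ and a curve of dipoles $(\Omega,W)\in C^1([0,\tau_0];L^2\times\mathbb R)$, with profiles $f(\cdot,\tau)$, such that $\Omega(0)=\Omega_L$ and*
$$P(\partial_\tau\Omega-\Delta\Omega)=0\ \text{ on every closed streamline},\qquad I[\Omega(\tau)]=\pi. \tag{1.3}$$
*The curve and its circulation $\Gamma=\int\Omega$ satisfy*
$$\operatorname{dist}_{L^2}(\Omega(\tau),\mathcal L)\ge c\tau,\qquad \Gamma'(\tau)=-f'(0,\tau)\,\Gamma(\tau). \tag{1.4}$$

*Comments on Theorem 1.1.*

*1. The averaged equation.* Averaging diffusion over closed streamlines is a classical idea; see Batchelor [6], Grad-Hogan [11], Rhines-Young [18] and Freidlin-Wentzell [9]. In (1.3) the streamlines and the boundary of the cell are unknowns. The vorticity vanishes on that boundary, so whatever diffuses across it is lost.

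*2. Difficulties.* The period of the orbits diverges at the separatrix, the diffusion coefficient degenerates at the center, and the equation is nonlocal in $\partial_\tau f$. The estimates needed for stability are critical at $\tau=0$, and they close through a logarithmic gain.

#### 1.3.2. Stability on the viscous time scale

We measure perturbations by
$$\mathbf d_\tau[h]=\|h\|_2^2+\int\Psi_-(\tau)|h| .$$
At $\tau=0$ this is the distance used in [14]. It also controls the weighted norm, since $\|x_2h\|_1\lesssim \mathbf d_\tau[h]^{1/2}+\mathbf d_\tau[h]$.

**Theorem 1.2 (Stability up to time $\tau_0/\nu$).** *There are $\tau_0,\kappa>0$ with the following property. For every $N$ there are $\delta_1,C>0$ such that, if*
$$\omega_0\ge0,\quad \|\omega_0\|_1+\|\omega_0\|_\infty\le N,\quad I[\omega_0]=\pi,\quad \delta:=\mathbf d_0[\omega_0-\Omega_L]+\nu^\kappa\le\delta_1,$$
*then the solution $\omega^\nu$ of (1.1) satisfies, for some function $\beta$ and all $0<t\le\tau_0/\nu$,*
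$$\mathbf d_{\nu t}\big[\omega^\nu(t,\cdot+\beta(t)e_1)-\Omega(\nu t)\big]\le C\delta,\qquad |\beta(0)|+|\beta'(t)-W(\nu t)|\le C\delta^{1/2}.$$

The normalization of the impulse costs nothing, because $\lambda\omega^\nu(\lambda t,x)$ solves (1.1) with viscosity $\lambda\nu$.

**Corollary 1.3 (The viscous Lamb-Chaplygin dipole).** *Let $\omega_0=\Omega_L$ and $0<\tau<\tau_0$. As $\nu\to0$,*
$$\liminf\operatorname{dist}_{L^2}(\omega^\nu(\tau/\nu),\mathcal L)\ge c\tau,\qquad \nu\beta(\tau/\nu)\to\int_0^\tau W,\qquad \int\omega^\nu(\tau/\nu)\to\Gamma(\tau).$$
*The limiting circulation has initial slope $-c_L^2\Gamma(0)$. The corresponding slope for the heat equation is $-c_L^2(\Gamma(0)-4)$.*

*Comments on Theorem 1.2.*

*1. Comparison with the formal theories.* The flow is quasi-steady on the viscous time scale, as assumed in [12]. However, no modulated Lamb dipole, including those of [16, 19], describes the limit $\nu\to0$ exactly. The last part of the corollary proves, in this limit, the enhanced loss of circulation seen in [13].

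*2. New ingredients.* We use an Arnold functional [5] with a time-dependent Casimir. Its coercivity comes from [14], and the use of such functionals for viscous flows follows Gallay-Šverák [10] and Dolce-Gallay [8].

The new difficulty is that $\Delta\Omega$ contains a measure of size one on $\Sigma$. We complete a square, in the spirit of the Alt-Caffarelli problem [4]. This turns the singular term into the integral of $f'(0)|U|^2$ over the region gained or lost by the vortex. That region is almost transported by the flow. Moreover $|U|^2=U\cdot\nabla\Phi$ outside the cell, where $\Phi$ is the velocity potential. The singular term is therefore a fast time derivative, up to terms that cancel or can be absorbed. No expansion of the boundary layer or of the wake is needed.

*3. Limitations.* The constant $\tau_0$ is small, and we do not describe the flow for large slow times. The exponent $\kappa$ is not optimized. Conditions (O) and (N) are used throughout; they hold automatically in Corollary 1.3.

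### 1.4. Structure of the paper

*1. Sketch of the proof of Theorem 1.1.* Section 2.1 parametrizes dipoles by their profiles. Section 2.2 turns (1.3) into a quasilinear parabolic equation on $[0,1]$, which is solved in Sections 2.3 and 2.4. Section 2.5 records the regularity needed later.

*2. Sketch of the proof of Theorem 1.2.* Section 3.1 introduces the Lyapunov functional, and Section 3.2 constructs two multipliers. Section 3.3 bounds the derivative of the functional by a quadratic term and two transport terms. Section 3.4 shows that the transport terms have small time integrals and concludes the proof. Section 3.5 proves the corollary.

### 1.5. Notations

We write $B_R=\{x\in H:|x|<R\}$ and $s_\pm=\max(\pm s,0)$. Unmarked integrals are over $H$. A prime on a profile is the derivative in its first variable, and a subscript $\tau$ on a function is the slow-time derivative. We fix
$$\theta=\tfrac34,\qquad \ell(\sigma)=\log(e/\sigma),\qquad \Lambda(\tau)=\tau^{-1}\ell(\tau)^{-1/\theta}.$$
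Note that $\Lambda\gtrsim1$ and $\Lambda\in L^1(0,1)$.

## 2. Construction of the adiabatic family

We use two known estimates. The first is the energy inequality [3, Corollary 2.5]:
$$E[h]\lesssim\|x_2h\|_1\|h\|_2. \tag{2.1}$$
The second is [14, Lemma 3.1 and Proposition 3.2]. The form $\mathcal S[h]=c_L^{-2}\|h\|_2^2-\int hGh$ on $L^2(B_1)$ has kernel spanned by $\partial_1\Omega_L$, and
$$\mathcal S[h]\gtrsim\|h\|_2^2\quad\text{if } I[h]=0\text{ and }h\perp\partial_1\Omega_L. \tag{2.2}$$

### 2.1. Dipoles with prescribed profile

Put $M=\max\Psi$, $u=\Psi/M$ and $F(\sigma)=f(M\sigma)$. For the Lamb dipole, $F_L(\sigma)=c_L^2M_L\sigma$.

Let $X=\{Z\in C[0,1]:Z(0)=0\}$, with the sup norm. Let $Y$ consist of the $Z\in X\cap C^1[0,1]\cap C^2(0,1)$ for which $(1-\sigma)Z''/\ell\to0$ at both endpoints. Set
$$\|Z\|_Y=\|Z'\|_\infty+\|(1-\sigma)Z''/\ell\|_\infty,\qquad |Z|_*=\|(1-\sigma)^{1/2}Z'\|_\infty .$$
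The embedding $Y\subset X$ is dense and compact. We denote by $\|\cdot\|_\theta$ the norm of the interpolation space $(X,Y)_{\theta,\infty}$.

**Lemma 2.1.** *We have $|Z|_*\lesssim\|Z\|_X^{1/3}\|Z\|_Y^{2/3}$ and $|Z'(\sigma)|\lesssim(1-\sigma)^{\theta-1}\|Z\|_\theta$.*

*Proof.* Suppose $\|Z\|_X+t\|Z\|_Y\le1$ with $t\le1$. Compare $Z'(\sigma)$ with a difference quotient. For $\sigma\ge\frac12$, a backward step of length $\frac14(t(1-\sigma))^{1/2}$ gives $|Z'|\lesssim(t(1-\sigma))^{-1/2}$. For $\sigma\le\frac12$, a forward step of length $\frac14t^{1/2}$ gives $|Z'|\lesssim t^{-1/2}\ell(t)\lesssim t^{-2/3}$. This proves the first estimate.

For the second, write $Z=\sum_{j\ge0}Z_j$ with $\|Z_j\|_X+2^{-j}\|Z_j\|_Y\lesssim2^{-j\theta}\|Z\|_\theta$. Sum the bounds above, using $|Z_j'|\le\|Z_j\|_Y$ instead when $2^j(1-\sigma)\le1$. ∎

Let $\mathfrak B$ be a sufficiently small closed ball about $F_L$ in $Y$. Let $\mathcal V=L^4_{\rm even}(B_2)\times\mathbb R$.

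**Lemma 2.2.** *For $F\in\mathfrak B$ there is a unique $(\Omega,W)$ near $(\Omega_L,1)$ in $\mathcal V$ with $\Omega=F(u_+)$ and $I[\Omega]=\pi$. The Hessian of $\Psi$ is uniformly bounded in $C^\theta$. For two profiles $F,\tilde F$,*
$$\|\Omega-\tilde\Omega\|_\infty+|W-\tilde W|\lesssim\|F-\tilde F\|_X,\qquad\|\nabla^2(\Psi-\tilde\Psi)\|_\infty\lesssim\|F-\tilde F\|_X^\theta .$$
*Let $x_c$ be the maximum point of $\Psi$, and put $N_F\psi=(\psi-u\,\psi(x_c))/M$. Then the linear map $(h,w)\mapsto(s,j)$ given by*
$$h-\mathbf 1_DF'(u)N_F\psi=s,\qquad I[h]=j,\qquad \psi=Gh-wx_2, \tag{2.3}$$
*is invertible on $\mathcal V$, uniformly in $F$.*

*Proof.* The map (2.3) is a compact perturbation of the identity. We show that it is injective at $F_L$. An element of the kernel satisfies
$$h=c_L^2\mathbf 1_{B_1}\psi-\lambda\Omega_L,\qquad \lambda=\psi(x_c)/M_L.$$
Differentiate the dipoles $R^{-3}\Omega_L(x/R)$ at $R=1$. This gives $(h_*,w_*)$ with
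$$h_*=c_L^2\mathbf 1_{B_1}\psi_*-2\Omega_L,\qquad I[h_*]=0,\qquad \psi_*(x_c)=-M_L.$$
Then $(h_1,w_1)=(h,w)-\frac\lambda2(h_*,w_*)$ satisfies $h_1=c_L^2\mathbf 1_{B_1}\psi_1$ and $I[h_1]=0$. Hence $\mathcal S[h_1]=0$. Since $h_1$ is even, (2.2) gives $h_1=0$, and then $w_1=0$. Evaluating at $x_c$ gives $\lambda=-\lambda/2$, so $(h,w)=0$.

Now consider the map $(\Omega,W)\mapsto(\Omega-F(u_+),I[\Omega]-\pi)$. Convergence in $\mathcal V$ implies uniform convergence of $\nabla\Psi$ and of $\Psi/x_2$. In particular $D\subset B_{3/2}$ near the Lamb dipole. For two nearby points of $\mathcal V$, the difference $M-\tilde M$ lies between the values of $\Psi-\tilde\Psi$ at their maximum points. Also $F(u_+)-F(\tilde u_+)$ equals $u-\tilde u$ times a function that is $L^4$-close to $F_L'\mathbf 1_{B_1}$.

Thus the map differs from its linearization at the Lamb dipole by a map with small Lipschitz constant. The contraction principle gives existence, uniqueness and Lipschitz dependence in $\mathcal V$. The equation then gives Lipschitz dependence in $L^\infty$.

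The odd extensions of the functions $\Omega$ are uniformly Lipschitz. Hence $\|\Omega-\tilde\Omega\|_{C^{1/4}}\lesssim\|F-\tilde F\|_X^\theta$, and Schauder estimates give the Hessian bounds. Finally, (2.3) is close in operator norm to its value at $F_L$. ∎

Since $\Psi$ is $C^2$-close to $\Psi_L$, it has the same geometry:

- $\Sigma$ is $C^1$-close to the unit semicircle. We have $|\Psi|\approx x_2\operatorname{dist}(x,\Sigma)$ in $B_5$, and $\Psi_-\approx x_2$ outside $B_2$.
- $\Psi$ has exactly three critical points in $\overline H$, all nondegenerate. They are the two endpoints of $\Sigma$, which are saddles, and the center $x_c$. The center lies on the $x_2$-axis, with $|x_c|<\frac12$.
- The function $r:=|\nabla\Psi|$ is comparable to the minimum of $1$ and the distance to these points. Thus $r^2\lesssim M-\Psi_+$ in $H$, and $u(1-u)\lesssim r^2$ in $D$.

For $0<\sigma<1$, the set $\{u=\sigma\}$ is a single closed curve. Define
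$$T(\sigma)=\oint_{u=\sigma}\frac{dl}{|\nabla u|},\qquad Q(\sigma)=\oint_{u=\sigma}|\nabla u|\,dl=\frac1M\int_\sigma^1TF,\qquad P\varphi(\sigma)=\frac1T\oint_{u=\sigma}\frac{\varphi\,dl}{|\nabla u|}.$$
Nondegeneracy of the critical points gives $T\approx\ell$, $Q\approx1-\sigma$ and $\oint x_2\,dl/|\nabla u|\lesssim1$. The divergence theorem gives $(TP\varphi)'=TP\operatorname{div}(\varphi\nabla u/|\nabla u|^2)$. Therefore, if $\|\varphi\|_{C^1}\le1$ and $\varphi$ vanishes on $\partial H$ and at $x_c$,
$$|P\varphi|\lesssim\frac{(1-\sigma)^{1/2}}{\ell(\sigma)},\qquad |T'|+|(P\varphi)'|\lesssim\frac1{\sigma^2(1-\sigma)^2}. \tag{2.4}$$

### 2.2. Reduction to a parabolic equation

Given $Z\in X$, solve (2.3) with $(s,j)=(Z(u_+),0)$. With the resulting $\psi$, set
$$K_FZ=F'\,P(N_F\psi).$$
For $Z\in Y$, set
$$A_FZ=\frac{(QZ')'}T=\frac QTZ''-\frac FMZ'.$$
Then $K_F\in L(X)$ is compact, and $A_F\in L(Y,X)$. Along a curve of profiles, $P\Omega_\tau=(1+K_F)F_\tau$ and $P\Delta\Omega=A_FF$. So (1.3) becomes
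$$F_\tau=\mathcal A(F)F,\qquad \mathcal A(F)=(1+K_F)^{-1}A_F. \tag{2.5}$$

**Lemma 2.3.** *The operator $\mathcal A(F)$ is well defined on $\mathfrak B$, and*
$$\|\mathcal A(F)-\mathcal A(\tilde F)\|_{L(Y,X)}\lesssim\eta:=\|F-\tilde F\|_X^\theta+|F-\tilde F|_*.$$
*Moreover, the functions $\psi,\tilde\psi$ associated with $Z$ satisfy $\|\psi-\tilde\psi\|_{L^\infty(B_2)}\lesssim\eta\|Z\|_X$.*

*Proof.* **Step 1. Matching the streamlines.** We use Moser's deformation argument. A diagonal matrix $L=1+O(\|F-\tilde F\|_X)$ maps the three critical points of $u$ to those of $\tilde u$. The function $q=\tilde u\circ L-u$ is $O(\eta)$ in $C^2(B_2)$ and vanishes on $\partial H$. It vanishes together with its gradient at the critical points.

Put $u_s=u+sq$. The vector field $-q\nabla u_s/|\nabla u_s|^2$ is then $O(\eta)$ in $W^{1,\infty}$, and $u_s$ is constant along its flow. Composing the time-one map with $L$ gives a bi-Lipschitz map $\Pi$ on $B_{3/2}$ with
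$$\tilde u\circ\Pi=u,\qquad \Pi(D)=\tilde D,\qquad\|\Pi-\mathrm{id}\|_{W^{1,\infty}}\lesssim\eta .$$
A change of variables and the coarea formula give
$$|\tilde T/T-1|+|\tilde Q/Q-1|\lesssim\eta,\qquad |\tilde P\varphi-P\varphi|\lesssim\eta\|\varphi\|_{C^1}.$$
Hence $\|A_F-A_{\tilde F}\|\lesssim\eta$.

**Step 2. The nonlocal term.** Let $\|Z\|_X=1$, so that $\tilde\psi$ is bounded in $C^1(B_2)$. Put $h^\sharp=\mathbf 1_D(F'(u)N_F\tilde\psi+Z(u))$. By Step 1,
$$|h^\sharp-\tilde h\circ\Pi|\lesssim\eta(1-u)^{-1/2}\quad\text{in }D,$$
and the right side is $O(\eta)$ in $L^{3/2}$. The gradient of the Green kernel is locally integrable, so $\int_D|G(x,x')-G(x,\Pi x')|\,dx'\lesssim\eta$. Changing variables, we obtain
$$\|G(\tilde h-h^\sharp)\|_\infty+|I[h^\sharp]|\lesssim\eta.$$
The pair $(h-h^\sharp,w-\tilde w)$ solves (2.3) with $s=-\mathbf 1_DF'(u)N_FG(\tilde h-h^\sharp)$ and $j=-I[h^\sharp]$. Thus $\psi-\tilde\psi=O(\eta)$ in $B_2$. With Step 1 and (2.4), this gives $\|K_F-K_{\tilde F}\|\lesssim\eta$.

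**Step 3. Invertibility.** It remains to show that $1+K_{F_L}$ is injective. If $Z+K_{F_L}Z=0$, then $h=c_L^2\mathbf 1_{B_1}(\psi-(P\psi)\circ u)$. Multiplying by $h$ and using $I[h]=0$ gives $\mathcal S[h]=0$. By (2.2), $h=0$. Since $x_2$ is not constant on streamlines, $w=0$, and hence $Z=0$. ∎

### 2.3. The analytic semigroup

**Lemma 2.4.** *The operator $\mathcal A_L=\mathcal A(F_L)$, with domain $Y$, generates an analytic semigroup on $X$.*

*Proof.* Write $A,K$ for the operators at $F_L$. Here $T$ is continuous and positive on $(0,1]$, and $T/\ell$ has a positive limit at $0$. The formula $Z'=-Q^{-1}\int_\sigma^1T\,AZ$ shows that $A:Y\to X$ is an isomorphism. Hence $\lambda-A$ and $\lambda-\mathcal A_L$ are Fredholm of index zero, and it suffices to prove resolvent estimates.

We claim that $|\lambda|\|Z\|_X\lesssim\|(\lambda-A)Z\|_X$ for $\operatorname{Re}\lambda\ge0$ and $|\lambda|$ large. Otherwise there are sequences with
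$$\|Z_n\|_X=|Z_n(\sigma_n)|=1,\qquad(\lambda_n-A)Z_n=o(|\lambda_n|),\qquad|\lambda_n|\to\infty,\qquad\lambda_n/|\lambda_n|\to\mu .$$
After passing to a subsequence, there are two cases.

Suppose first that $|\lambda_n|(1-\sigma_n)$ is bounded. In the variable $t=|\lambda_n|(1-\sigma)/c_L^2$, the $Z_n$ are uniformly Lipschitz. A limit is a nonzero bounded solution of $(tZ')'=\mu Z$ on $(0,\infty)$. It must be a multiple of the modified Bessel function $I_0(2\sqrt{\mu t})$, which is unbounded. This is a contradiction.

Suppose next that $|\lambda_n|(1-\sigma_n)\to\infty$. Choose $\epsilon_n$ with $\epsilon_n^2|\lambda_n|T(\max(\sigma_n,\epsilon_n))=Q(\sigma_n)$, and put $t=(\sigma-\sigma_n)/\epsilon_n$. Then $\epsilon_n=o(1-\sigma_n)$, so $Q/Q(\sigma_n)\to1$ locally uniformly in $t$. Since $\ell$ is slowly varying, $T/T(\max(\sigma_n,\epsilon_n))\to1$ in $L^1_{\rm loc}$. The equation bounds the rescaled derivatives locally. A limit is a nonzero bounded solution of $Z''=\mu Z$, either on $\mathbb R$ or on a half-line with a Dirichlet condition. This is also impossible, and the claim follows.

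Finally, $(\lambda-\mathcal A_L)Z=\varphi$ is equivalent to
$$Z+\lambda(\lambda-A)^{-1}KZ=(\lambda-A)^{-1}(1+K)\varphi .$$
Since $K$ is compact, $\lambda(\lambda-A)^{-1}K\to K$ in norm. As $1+K$ is invertible, the resolvent estimate holds for $\mathcal A_L$ as well. ∎

For a Banach space $V$ and $0<\alpha<1$, let $\mathcal W^\alpha_\tau(V)$ be the space with norm
$$\sup_{0<t\le\tau}\|\varphi(t)\|_V+\sup_{0<s<t\le\tau}\Big(\frac s{t-s}\Big)^\alpha\|\varphi(t)-\varphi(s)\|_V .$$
We use weighted maximal Hölder regularity for analytic semigroups [15, §4.3]. It states that $\mathcal J\varphi(t)=\int_0^te^{(t-s)\mathcal A_L}\varphi(s)\,ds$ satisfies, uniformly for $\tau\le1$,
$$\|\mathcal J\varphi\|_{\mathcal W^\alpha_\tau(Y)}+\sup_{t\le\tau}t^\alpha\|\partial_t\mathcal J\varphi(t)\|_{(X,Y)_{\alpha,\infty}}\lesssim\|\varphi\|_{\mathcal W^\alpha_\tau(X)}. \tag{2.6}$$

### 2.4. Proof of Theorem 1.1

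**Step 1. Free evolution.** Let $F^0(\tau)=e^{\tau\mathcal A_L}F_L$ and $Z_0=\mathcal A_LF_L$. Approximating $Z_0$ in $X$ by elements of $Y$ shows that $\|F^0-F_L\|_{\mathcal W^\theta_\tau(Y)}\to0$ as $\tau\to0$.

We have $Z_0=-c_L^2F_L-K_{F_L}Z_0$. By (2.4), $Z_0$ has modulus of continuity $C/\ell$. So for each $\epsilon\in(0,1)$ it lies within $C/\ell(\epsilon)$ of a function with $Y$-norm $O(\epsilon^{-2})$. Taking $\epsilon=\tau^{\theta/4}$ gives
$$\tau^\theta\|e^{\tau\mathcal A_L}Z_0\|_\theta\lesssim\ell(\epsilon)^{-1}+\tau^\theta\epsilon^{-2}\lesssim\ell(\tau)^{-1}. \tag{2.7}$$

**Step 2. Fixed point.** Let $\rho_0$ be the radius of $\mathfrak B$, and let $L_0=\sup_{F,\tilde F\in\mathfrak B}\|\mathcal A(F)\tilde F\|_X$. Let $\mathfrak S$ be the convex set of curves with
$$F(0)=F_L,\qquad\|F-F_L\|_{\mathcal W^\theta_{\tau_0}(Y)}\le\rho_0,\qquad\|F(t)-F(s)\|_X\le L_0|t-s| .$$
By Lemma 2.1, its closure $\overline{\mathfrak S}$ in the norm $\sup_t|\cdot|_*$ is compact. The same lemma gives $|F(t)-F_L|_*\lesssim t^{1/3}$ and
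$$|F(t)-F(s)|_*\lesssim s^{1/3}\Big(\frac{t-s}s\Big)^{\frac13+\frac{2\theta}3}\le s^{1/3}\Big(\frac{t-s}s\Big)^{\theta}\qquad(s<t\le2s).$$
By Lemma 2.3, the map $F\mapsto\mathcal Q_F:=\mathcal A(F(\cdot))-\mathcal A_L$ extends continuously to $\overline{\mathfrak S}$, and
$$\|\mathcal Q_F\|_{\mathcal W^\theta_\tau(L(Y,X))}\lesssim\tau^{1/3}\qquad(\tau\le\tau_0). \tag{2.8}$$

For small $\tau_0$, (2.6) allows us to solve $\hat F=F^0+\mathcal J(\mathcal Q_F\hat F)$ by a Neumann series. Step 1 and the equation $\hat F_\tau=\mathcal A(F)\hat F$ show that $\hat F\in\mathfrak S$. If $F_n\to F$ in $\overline{\mathfrak S}$, interpolation gives $\mathcal Q_{F_n}\to\mathcal Q_F$ in $\mathcal W^{\theta/2}_{\tau_0}$. Then (2.6) with $\alpha=\theta/2$ gives $\hat F_n\to\hat F$.

Schauder's theorem yields a solution $F\in\mathfrak S$ of (2.5). By (2.6)–(2.8), it belongs to $C([0,\tau_0];Y)\cap C^1([0,\tau_0];X)$, and
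$$F_\tau\in\mathcal W^\theta_{\tau_0}(X),\qquad\|F_\tau(\tau)\|_\theta\lesssim\Lambda(\tau)^\theta. \tag{2.9}$$

**Step 3. The averaged equation.** By Lemma 2.2, the corresponding $(\Omega,W)$ is Lipschitz in $\tau$ with values in $L^\infty\times\mathbb R$. Its difference quotients solve (2.3) with $s=F_\tau(u_+)+o(1)$ in $L^4$ and $j=0$. Hence the curve is $C^1$ in $\mathcal V$, and (2.5) gives (1.3). Moreover,
$$\Gamma'=\int_0^1(QF')'\,d\sigma=-Q(0)F'(0)=-f'(0)\Gamma.$$

**Step 4. Departure from the Lamb family.** Near $\Omega_L$, the set $\mathcal L$ is a $C^1$ submanifold of $L^2$. Its tangent space is spanned by $\Omega_L$, $x\cdot\nabla\Omega_L$ and $\partial_1\Omega_L$. It suffices to show that $\Omega_\tau(0)$ is not tangent.

Suppose it is. By evenness, $\Omega_\tau(0)=a_1\Omega_L+a_2\,x\cdot\nabla\Omega_L$. Conservation of impulse gives $a_1=3a_2$. The divergence theorem gives $P(x\cdot\nabla u)=-2|\{u>\sigma\}|/T$. So (1.3) at $\tau=0$ reads
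$$(a_1+c_L^2)\,\sigma=2a_2\,|\{u>\sigma\}|/T(\sigma).$$
Let $\sigma\to0$. Since $T\approx\ell$, we get $a_2=0$. Then $a_1=0$ and $a_1=-c_L^2$, a contradiction. ∎

### 2.5. Regularity of the profile

Extend $F$ to $[0,\infty)$ by $F(1+t)=2F(1)-F(1-t)$ for $0\le t\le1$, and by $F(\sigma+2)=F(\sigma)+2F(1)$. Put $f(s,\tau)=F(s/M,\tau)$. Then $f$ is $C^1$, $f_\tau(0)=0$ and $|f_\tau(s)|\lesssim1+s$. Also $\sup|f'-c_L^2|\to0$ as $\tau_0\to0$. By Step 3 above,
$$\Omega_\tau=\mathbf 1_D\big(f_\tau(\Psi)+f'(\Psi)\Psi_\tau\big),\qquad |U_\tau|\lesssim1,\qquad|\Psi_\tau|\lesssim x_2 .$$

**Proposition 2.5.** *For $0\le s<M$ and $s'\ge0$,*
$$|f'(s')-f'(s)|\lesssim\frac{\Lambda^{1/2}|s'-s|}{(M-s)^{1/2}},\qquad|f_\tau(s')-f_\tau(s)|\lesssim\Big(\frac{\Lambda^{1/2}}{(M-s)^{1/2}}+\Lambda\Big)|s'-s|. \tag{2.10}$$
*For $0<s<M$,*
$$(M-s)|f''(s)|\lesssim\min\{\Lambda^{1/2},\ell(s/M)\}. \tag{2.11}$$
*On $\mathcal K_\epsilon=\{(\tau,x):\tau\ge\epsilon,\ \epsilon\le u\le1-\epsilon\}$, the functions $T(u)$ and $R:=\Delta\Omega-\Omega_\tau$ are Hölder continuous, with a fixed exponent and norms $O(\epsilon^{-C})$.*

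*Proof.* Let $Z=F_\tau$. Lemma 2.1 and (2.9) give
$$|Z'|\lesssim\Lambda^\theta(1-\sigma)^{\theta-1}\le\Lambda^{1/2}(1-\sigma)^{-1/2}+\Lambda. \tag{2.12}$$
With $\hat Z=Z+K_FZ$, the equation says
$$F''=\frac TQ\Big(\hat Z+\frac{FF'}M\Big)=\frac TQ\bigg(\hat Z(\sigma)-F(\sigma)\frac{\int_\sigma^1T\hat Z}{\int_\sigma^1TF}\bigg). \tag{2.13}$$

For $\sigma\le\frac12$, we have $T|Z|\lesssim\ell(\sigma)\min(1,\Lambda\sigma)\lesssim\Lambda^{1/2}$. By (2.4), $T|K_FZ|+TF\lesssim1$.

For $\sigma\ge\frac12$, (2.12) and (2.4) bound the oscillations of $\hat Z$ and $F$ on $[\sigma,1]$ by
$$C\min\{1,(\Lambda(1-\sigma))^\theta\}+C(1-\sigma)^{1/2}\lesssim(\Lambda(1-\sigma))^{1/2}.$$

In both cases, (2.13) gives $|F''|\lesssim\Lambda^{1/2}(1-\sigma)^{-1/2}$. Together with $F\in\mathfrak B$, this proves (2.11).

Next, $f_\tau=Z-\sigma F'M_\tau/M$, and $|\int_\sigma^{\sigma'}|1-t|^{-1/2}dt|\lesssim|\sigma'-\sigma|(1-\sigma)^{-1/2}$. This gives (2.10) for $s'\le2M$. For larger $s'$, it follows from the bounds on $f'$ and $f_\tau$.

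Finally, let $\tau\ge\epsilon$ and $\epsilon\le\sigma\le1-\epsilon$. By (2.4), (2.12) and (2.13), the functions $T,Z,F''$ are Lipschitz in $\sigma$. By $F\in\mathfrak S$, (2.9) and the proof of Lemma 2.3, they are Hölder in $\tau$, and so is $u_\tau=N_F\psi$. All these constants are $O(\epsilon^{-C})$. The last assertion now follows from
$$R=F''(u)|\nabla u|^2-(FF')(u)/M-F'(u)u_\tau-Z(u).\qquad∎$$

## 3. Stability on the viscous time scale

In Sections 3.1 and 3.3, $\omega\in H^1_0(H)$ is any function with $\omega\ge0$, $\|\omega\|_1+\|\omega\|_\infty\le N$ and $I[\omega]=\pi$. We fix $\tau\in(0,\tau_0]$, put $h=\omega-\Omega$, and assume $\mathbf d:=\mathbf d_\tau[h]\le1$. Constants may depend on $N$. By (2.1),
$$\|\nabla Gh\|_{H^1}^2\lesssim\mathbf d. \tag{3.1}$$

### 3.1. Coercivity of the Lyapunov functional

Let $g=f^{-1}$ and $\mathcal C(w,\tau)=\int_0^wg$. Define
$$\mathcal H=\int\big(\mathcal C(\omega)-\mathcal C(\Omega)\big)-E[\omega]+E[\Omega].$$
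This functional is unchanged by horizontal translation of $\omega$. Since $g(\Omega)=\Psi_+$ and $I[h]=0$,
$$\mathcal H=\int\big(\mathcal C(\omega)-\mathcal C(\Omega)-g(\Omega)h\big)+\int\Psi_-\omega-E[h]. \tag{3.2}$$
In particular $\mathcal H\lesssim\mathbf d$. Fix $\varpi\in C_c^\infty(B_1)$, odd in $x_1$, with $\int\varpi\,\partial_1\Omega_L\ne0$. The next lemma adapts [14, Proposition 3.5].

**Lemma 3.1.** *If $\tau_0$ and $\mathbf d$ are small and $h\perp\varpi$, then $\mathcal H\gtrsim\mathbf d$.*

*Proof.* Fix a small $\eta>0$. For small $\tau_0$ we have $|g'-c_L^{-2}|\le\eta$, and $\Psi_-\gtrsim\eta x_2$ outside $B_{1+\eta}$. Let $h_1=h\mathbf 1_{B_1}$ and $h_2=h-h_1$. If $\mathbf d\le\eta^3$, then
$$|I[h_1]|\le\|x_2h_2\|_1\lesssim\eta^{1/2}\|h\|_2+\eta^{-1}\mathbf d\lesssim(\eta\mathbf d)^{1/2}.$$
By (2.1) and Cauchy-Schwarz, $E[h]\le E[h_1]+C\eta^{1/4}\mathbf d$.

Write $h_1=h'+s\,\partial_1\Omega_L+\pi^{-1}I[h_1]\Omega_L$, with $h'$ as in (2.2). Orthogonality to $\varpi$ gives $|s|\lesssim\|h'\|_2$. Therefore $\mathcal S[h_1]\ge c\|h_1\|_2^2-CI[h_1]^2$. Now (3.2) gives $\mathcal H\ge(c-C\eta^{1/4})\mathbf d$, with $c,C$ independent of $\eta$ and $N$. ∎

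### 3.2. Two multipliers

Write $a=f'(0,\tau)$. Fix a smooth radial cutoff $\zeta$, equal to $1$ on $B_4$ and supported in $B_5$.

**Lemma 3.2 (Separatrix multiplier).** *There is a function $\varphi_0$ with $|\varphi_0|\lesssim1$, $|\nabla\varphi_0|\lesssim r$ and $|\partial_\tau\varphi_0|\lesssim\Lambda$, such that:*

1. *$\nabla\varphi_0=aU$ on $\Sigma$;*
2. *$U\cdot\nabla\varphi_0\le ar^2+Cr\Psi$ in $D$;*
3. *$U\cdot\nabla\varphi_0\ge ar^2$ in $B_3\setminus D$;*
4. *outside $B_3$, $(U-be_1+\xi)\cdot\nabla\varphi_0\ge a|\nabla(\zeta\Psi)|^2-C|\xi|^2$ for all $\xi\in\mathbb R^2$ and all small $b$.*

*Proof.* On $\{\rho\ge2\}$, let $\Phi$ be the potential of $U$ that is odd in $x_1$. Extend it to $\{\rho\ge0.6\}$ by solving $\partial_\rho\Phi=U\cdot e_\rho$. Since $\operatorname{curl}U=\Omega$,
$$\nabla\Phi-U=\frac{e_\vartheta}\rho\int_\rho^\infty\Omega(\rho',\vartheta)\rho'\,d\rho'=O(\Psi_+).$$

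Choose a smooth nondecreasing function $n(\rho)$ equal to $0$ for $\rho\le0.6$, to $1$ on $[0.8,2]$, and to a large constant for $\rho\ge3$. Choose a smooth nondecreasing $\Theta$, with $\Theta'$ compactly supported, that is the identity on the values taken by $n\Phi$ in $B_5$. Set
$$\varphi_0=a\,\Theta(n\Phi).$$
Property 1 and the first two bounds are immediate. The function $\Theta'(n\Phi)$ is supported in a strip $|x_1|\lesssim1$, where $\Phi_\tau$ is bounded. By (2.10), $|a_\tau|\lesssim\Lambda$. This gives the bound on $\partial_\tau\varphi_0$.

In $B_3$ we have
$$U\cdot\nabla\varphi_0=a\big(n\,U\cdot\nabla\Phi+n'\,\Phi\,U\cdot e_\rho\big).$$
For the Lamb dipole and $\rho\ge1$, $\Phi=-(\rho+\rho^{-1})\cos\vartheta$ and $U\cdot e_\rho=-(1-\rho^{-2})\cos\vartheta$. Oddness and $C^1$-closeness show that $\Phi\,U\cdot e_\rho\ge0$ for $2\le\rho\le3$. This proves 3.

On the part of $\partial H$ where $0.6\le\rho\le0.8$, the function $U\cdot e_\rho$ has the sign of $x_1$, while $\Phi$ has the opposite sign. In this half-annulus it follows that $\Phi\,U\cdot e_\rho\le Cx_2\lesssim r\Psi$. This proves 2.

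Outside $B_3$, we have $\nabla\varphi_0=an\Theta'U$ and $|U|\approx1$. The left side of 4 is therefore at least $an\Theta'\,(|U|^2/2-C|\xi|^2)$. Since $\Theta'=1$ on $\operatorname{supp}\zeta$ and $n$ is large, 4 follows. ∎

The second multiplier is the usual corrector of averaging theory.

**Lemma 3.3 (Cell multiplier).** *There is a function $\varphi_1$, supported in $\overline D$, with $|\varphi_1|\lesssim\Lambda^{1/2}$ and*
$$\int_DRw=-\int_D\varphi_1\,U\cdot\nabla w\qquad\text{for all }w\in H^1(D). \tag{3.3}$$
*There is also $m\ge1$ with the following property. For each $\eta\in(0,1)$, some function $\varphi^\eta(\tau,x)$, compactly supported in $x\in B_2$, satisfies*
$$\|\varphi_1-\varphi^\eta\|_{L^2_{\tau,x}}\lesssim\eta,\qquad\|\varphi^\eta\|_{W^{1,\infty}_{\tau,x}}\lesssim\eta^{-m}.$$

*Proof.* Fix $\tau$. Let $\mathsf X_t$ be the flow of $U$, and let $\mathsf T=T(u)/M$ be its period. Set
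$$\varphi_1(x)=\frac1{\mathsf T}\int_0^{\mathsf T}t\,R(\mathsf X_tx)\,dt .$$
Since $PR=0$, the derivative of $\varphi_1$ along the flow is $R$.

The function $R$ differs from $R_1=f''(\Psi)r^2-f'(\Psi)\Psi_\tau$ by a function of $\Psi$, so $R=R_1-PR_1$. By (2.11),
$$|\varphi_1|\le2\oint|R_1|\frac{dl}r\lesssim(M-\Psi)|f''(\Psi)|+1\lesssim\min\{\Lambda^{1/2},\ell(u)\}.$$
Integration along the orbits gives (3.3) for smooth $w$. The general case follows by density, because $R$ and $\varphi_1$ are bounded for $\tau>0$.

On $\mathcal K_\epsilon$ we have $\mathsf T\lesssim\ell(\epsilon)$. Since $U$ is Lipschitz in $(\tau,x)$, its flow up to this time has Lipschitz constant $O(\epsilon^{-C})$. By Proposition 2.5, $\varphi_1$ is Hölder on $\mathcal K_\epsilon$, with a fixed exponent and norm $O(\epsilon^{-C})$. The rest of its support has measure $O(\epsilon\ell(\epsilon))$, and $\varphi_1\in L^4_{\tau,x}$. Cutting off and mollifying, at scales that are fixed powers of $\eta$, produces $\varphi^\eta$. ∎

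### 3.3. The dissipation inequality

For small $b$ and for $\varepsilon\in(0,1)$, define
$$\psi=Gh-bx_2,\qquad v=\nabla^\perp\psi,\qquad V=U+v,$$
$$\chi=\mathbf 1_{\{\omega>\varepsilon\}},\qquad y=(g(\omega)-g(\varepsilon))_+,\qquad k=y-\zeta\Psi,\qquad z=y-\Psi_+,$$
$$\mathcal D=\int\chi|\nabla k|^2,\qquad \mathbf e=\mathbf d+b^2+\varepsilon .$$
Thus $y$ is the vorticity expressed in units of the stream function, and $\chi$ marks the region occupied by the vortex. Note that $k=z$ in $D$, and that $\nabla y=0$ a.e. on $\{\chi=0\}$. From (3.1) and $0\le g(\omega)-y\lesssim\min(\omega,\varepsilon)$, we get
$$\|z\|_2^2+\int y\Psi_-+\|v\|_{H^1(B_4)}^2\lesssim\mathbf e .$$

We first show that $\mathcal D$ controls the layer where $\chi$ and $\mathbf 1_D$ differ.

**Lemma 3.4.** *We have*
$$\int\frac{h^2}r+\int_{B_3}r\,(|z|+|v|)\,|\chi-\mathbf 1_D|\lesssim\mathbf e+(\mathbf e\mathcal D)^{1/2}.$$

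*Proof.* **Step 1. A vector field.** We construct a bounded field $\mathbf X$ on $B_4$ with $|\nabla\mathbf X|\lesssim1/r$ and
$$\operatorname{div}\mathbf X\ge c/r-C,\qquad\mathbf X\cdot\nabla\Psi\ge cr-C\mathbf 1_{\{u>1/2\}} .$$
In polar coordinates centered at the right saddle,
$$\nabla\Psi=-\mu\rho(\sin2\vartheta\,e_\rho+\cos2\vartheta\,e_\vartheta)+O(\rho^{1+\theta}),\qquad\mu\approx1.$$
Near this point take $\mathbf X=(1-2\sin2\vartheta)e_\rho-\cos2\vartheta\,e_\vartheta$. Then $\operatorname{div}\mathbf X=1/\rho$, and
$$\mathbf X\cdot\nabla\Psi=\mu\rho(1-\sin2\vartheta+\sin^22\vartheta)+O(\rho^{1+\theta}).$$
Use the reflected field near the left saddle, $(x-x_c)/|x-x_c|$ near the center, and $\nabla\Psi$ elsewhere. A partition of unity gives $\mathbf X$.

**Step 2. Two identities.** Put $m_1=z^2/2$ and $m_2=m_1+y\Psi_-$. Both are non-negative, vanish on $\partial H$, and have integral $O(\mathbf e)$. In $B_4$,
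$$\nabla m_1=\chi z\nabla k+|z||\chi-\mathbf 1_D|\nabla\Psi,\qquad\nabla m_2=\chi k\nabla k+|\Psi||\chi-\mathbf 1_D|\nabla\Psi .$$
Let $\zeta_1$ be a cutoff equal to $1$ on $B_3$ and vanishing near $|x|=4$. We use $\int\operatorname{div}(\zeta_1m_i\mathbf X)=0$. On $\{u>\frac12\}$ we have $|\chi-\mathbf 1_D|\lesssim z^2$, so this set contributes an error $O(\mathbf e)$.

For $i=1$ we obtain
$$\int\zeta_1\big(z^2/r+r|z||\chi-\mathbf 1_D|\big)\lesssim\mathbf e+(\mathbf e\mathcal D)^{1/2}.$$
Since $|h|\lesssim|z|+\varepsilon$, and $r\approx1$ outside $B_3$, this bounds the terms in $h$ and $z$.

For $i=2$ we obtain
$$\int\zeta_1r|\Psi||\chi-\mathbf 1_D|\lesssim\mathbf e+\int\zeta_1\chi|k||\nabla k|.$$
In $B_4$ we have $|k|\le|z|+\Psi_-$ and $\chi\Psi_-^2\lesssim r|\Psi||\chi-\mathbf 1_D|$. Young's inequality gives
$$\int_{B_3}r|\Psi||\chi-\mathbf 1_D|\lesssim\mathbf e+\mathcal D. \tag{3.4}$$

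**Step 3. A trace estimate.** We claim that, for every $\lambda>0$,
$$\int_{B_3}r|v|\,\mathbf 1_{\{|\Psi|<\lambda|v|\}}\lesssim\lambda\|v\|^2_{H^1(B_4)}. \tag{3.5}$$
This is clear away from $\Sigma\cup\partial H$. Near that set, use finitely many $C^1$ charts $(s,t)$ in which $r\approx\varrho(s)$ and $|\Psi|\approx\varrho(s)|t|$. Here $\varrho=1$ at regular points. A neighborhood of a saddle is covered by sectors $|t|\le|s|$, on which $\varrho=|s|$. In each chart the integral in $t$ is at most $C\lambda\sup_t|v|^2$, and $\int\sup_t|v|^2ds\lesssim\|v\|_{H^1}^2$. This proves (3.5).

Combining (3.4) and (3.5),
$$\int_{B_3}r|v||\chi-\mathbf 1_D|\lesssim\lambda^{-1}(\mathbf e+\mathcal D)+\lambda\mathbf e.$$
It remains to optimize in $\lambda$. ∎

**Proposition 3.5.** *Let*
$$\mathcal P=-\int g'(\omega)|\nabla\omega|^2+\int\omega^2+\int\big(\mathcal C_\tau(\omega)-\mathcal C_\tau(\Omega)\big).$$
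*Then*
$$\mathcal P\le C\Lambda\mathbf e+\int\chi\,V\cdot\nabla\varphi_0-\int\varphi_1\,V\cdot\nabla y. \tag{3.6}$$

*Proof.* We write $\mathcal E$ for any quantity bounded by $C\Lambda\mathbf e+C(\Lambda\mathbf e\mathcal D)^{1/2}$. Put $p=f'(g(\omega))$ and $p_*=f'(\Psi_+)$. Since $|g(\omega)-\Psi_+|\approx|h|$, (2.10) gives
$$|p-p_*|\lesssim\Lambda^{1/2}|h|/r. \tag{3.7}$$

**Step 1. Completing the square.** We have $p\nabla y=\nabla(\omega-\varepsilon)_+$. Hence
$$\int g'(\omega)|\nabla\omega|^2\ge\int p|\nabla y|^2=\int\chi p|\nabla k|^2+\int\nabla(\omega-\varepsilon)_+\cdot\nabla(\zeta\Psi)+\int\chi p\,\nabla(\zeta\Psi)\cdot\nabla k .$$
The function $\Delta(\zeta\Psi)+\Omega$ is supported in $B_5\setminus B_4$ and is $O(x_2)$. So the second term on the right is $\int\omega\Omega+O(\mathbf e)$.

In the third term, (3.7) allows us to replace $p$ by $p_*$, with an error $\mathcal E$. The field $p_*\nabla(\zeta\Psi)$ is continuous across $\Sigma$. Its divergence is $\Delta\Omega$ in $D$ and $a\Delta(\zeta\Psi)$ outside. Therefore
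$$\int\chi p_*\nabla(\zeta\Psi)\cdot\nabla k=-\int_Dy\,\Delta\Omega-\int\chi p_*|\nabla(\zeta\Psi)|^2+O(\mathbf e).$$
Now use $y=k+\Psi$ in $D$, and $-\int_D\Psi\Delta\Omega=\int_Dp_*r^2$. This gives
$$-\int g'(\omega)|\nabla\omega|^2+\int\omega^2\le-c\mathcal D+\int\Omega h+\int_Dk\,\Delta\Omega+S+\mathcal E, \tag{3.8}$$
where
$$S=\int(\chi-\mathbf 1_D)\,p_*|\nabla(\zeta\Psi)|^2 .$$

**Step 2. The separatrix term.** We compare the integrand of $S$ with $(\chi-\mathbf 1_D)V\cdot\nabla\varphi_0$ in three regions.

- In $D$, only $\{\chi=0\}$ contributes, and there $\Psi=|z|$. By (2.10) with $s=0$ and Lemma 3.2(2), $-p_*r^2\le-U\cdot\nabla\varphi_0+C\Lambda^{1/2}r|z|$.
- In $B_3\setminus D$, we have $p_*=a$, and Lemma 3.2(3) applies.
- Outside $B_3$, we use Lemma 3.2(4) with $\xi=\nabla^\perp Gh$, together with (3.1).

In $B_3$, replacing $U$ by $V$ costs at most $C\int_{B_3}r|v||\chi-\mathbf 1_D|$. Lemma 3.4 therefore gives
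$$S\le\int(\chi-\mathbf 1_D)V\cdot\nabla\varphi_0+\mathcal E.$$

The field $U$ is tangent to $\partial D$ and runs counterclockwise, and $\psi=0$ on $\partial H$. Stokes' theorem and Lemma 3.2(1) give
$$-\int_DV\cdot\nabla\varphi_0=\oint_{\partial D}\psi\,d\varphi_0=\int_\Sigma a r\psi\,dl .$$
On the other hand, $h=-\Delta\psi$, and the outer normal derivative of $\Omega|_D$ on $\Sigma$ is $-ar$. Green's formula gives
$$\int\Omega h=-\int_D\psi\Delta\Omega-\int_\Sigma ar\psi\,dl.$$
The two line integrals cancel, and we obtain
$$\int\Omega h+S\le-\int_D\psi\,\Delta\Omega+\int\chi V\cdot\nabla\varphi_0+\mathcal E. \tag{3.9}$$

**Step 3. Time dependence of the Casimir.** We have $\mathcal C_\tau(w)=-\int_0^{g(w)}f_\tau(s)\,ds$ and $f_\tau(0)=0$. By (2.10) and Lemma 3.4,
$$\int\big(\mathcal C_\tau(\omega)-\mathcal C_\tau(\Omega)\big)=-\int_Df_\tau(\Psi)k+\mathcal E=-\int_D\Omega_\tau k+\int_Dp_*k\,\Psi_\tau+\mathcal E .$$
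In $D$, (2.10) gives $|h-p_*k|\lesssim\Lambda^{1/2}h^2/r+\varepsilon$. Outside $D$,
$$\int_{H\setminus D}|h\Psi_\tau|\lesssim\int_{H\setminus D}x_2\omega\lesssim\mathbf e+\int_{B_3}r|z||\chi-\mathbf 1_D| .$$
Hence $\int_Dp_*k\Psi_\tau=\int h\Psi_\tau+\mathcal E$. Since $I[h]=I[\Omega_\tau]=0$ and $G$ is symmetric, $\int h\Psi_\tau=\int\Omega_\tau\psi$. Adding (3.8) and (3.9), we find
$$\mathcal P\le-c\mathcal D+\int_DR\,(k-\psi)+\int\chi V\cdot\nabla\varphi_0+\mathcal E .$$

**Step 4. The cell term.** In $D$ we have the exact identity $V\cdot\nabla y=U\cdot\nabla(k-\psi)+v\cdot\nabla k$. By (3.3),
$$\int_DR\,(k-\psi)=-\int\varphi_1V\cdot\nabla y+\int\varphi_1\,v\cdot\nabla k .$$
On $D\cap\{\chi=0\}$ we have $|\nabla k|=r$. So the last integral is at most
$$C\Lambda^{1/2}\Big((\mathbf e\mathcal D)^{1/2}+\int_Dr|v|(1-\chi)\Big),$$
which is of the form $\mathcal E$ by Lemma 3.4. Finally, $-c\mathcal D+\mathcal E\le C\Lambda\mathbf e$ by Young's inequality. ∎

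### 3.4. Modulation and proof of Theorem 1.2

**Step 1. Set-up.** We choose $\beta(t)$ so that
$$\omega(\tau,x):=\omega^\nu\big(\tau/\nu,\,x+\beta(\tau/\nu)e_1\big)$$
is orthogonal to $\varpi$. Since $\Omega$ is even, this means $h\perp\varpi$. The implicit function theorem defines $\beta$ as long as $\omega$ is $L^2$-close to $\Omega_L$. It also shows that $\beta$ is $C^1$ for $t>0$ and that $|\beta(0)|\lesssim\delta^{1/2}$.

Fix a small $\delta_*$. We work on the maximal subinterval of $[0,\tau_0]$, starting at $0$, on which $\mathbf d\le\delta_*$. It is nontrivial if $\delta_1$ is small. With $b=\beta'-W$, equation (1.1) becomes
$$\nu(\partial_\tau\omega-\Delta\omega)+V\cdot\nabla\omega=0. \tag{3.10}$$
Testing with $\varpi$ gives
$$b\int\omega\,\partial_1\varpi=\nu\int\omega\Delta\varpi+\int\big(hU+\omega\nabla^\perp Gh\big)\cdot\nabla\varpi.$$
Hence
$$|b|\lesssim\mathbf d^{1/2}+\nu. \tag{3.11}$$
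In particular $V$ is bounded. By (1.2), $\iint|\nabla\omega|^2\,dx\,d\tau\lesssim1$.

Transport conserves both $\int\mathcal C(\omega)$, for frozen $\mathcal C$, and $E[\omega]$. Also $\int(g(\Omega)-G\Omega)\Omega_\tau=-WI[\Omega_\tau]=0$. Therefore
$$\frac{d\mathcal H}{d\tau}=\mathcal P .$$
By translation invariance and (3.2), $\mathcal H(0)\lesssim\mathbf d_0[\omega_0-\Omega_L]$.

**Step 2. The transport terms.** Let $\gamma=\gamma(\omega,\tau)$ be $C^2$ in $\omega$ and Lipschitz in $\tau$. Suppose that either $\gamma$ vanishes for small $\omega$, or the test function $\varphi$ has compact support in $H$. Then (3.10) gives, on any time interval $[0,\tau]$,
$$\iint\gamma\,V\cdot\nabla\varphi=\nu\Big[\int\gamma\varphi\Big]_0^\tau+\nu\iint\big(\gamma''|\nabla\omega|^2\varphi+\gamma'\nabla\omega\cdot\nabla\varphi-\gamma_\tau\varphi-\gamma\varphi_\tau\big). \tag{3.12}$$

We integrate (3.6) in time. We then average in $\varepsilon$ against a smooth probability density, rescaled to the interval $(\nu^{1/3},2\nu^{1/3})$.

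The average of $\chi$ is a function $\gamma(\omega)$ with $|\gamma'|\lesssim\nu^{-1/3}$ and $|\gamma''|\lesssim\nu^{-2/3}$. It is supported on a set of area $O(\nu^{-1/3})$. By (3.12), Lemma 3.2 and $\Lambda\in L^1$,
$$\Big|\iint\gamma(\omega)\,V\cdot\nabla\varphi_0\Big|\lesssim\nu^{1/3}.$$

For the other term, note that $y$ is a Lipschitz function of $(\omega,\tau)$, uniformly in $\varepsilon$. Mollify it in $\omega$ at scale $\nu^{1/2}$. This changes it by $O(\nu^{1/2})$ and gives a second derivative of size $O(\nu^{-1/2})$. By (3.12),
$$\Big|\iint\varphi^\eta\,V\cdot\nabla y\Big|=\Big|\iint y\,V\cdot\nabla\varphi^\eta\Big|\lesssim\nu^{1/2}\eta^{-m}.$$
Since $V\cdot\nabla y$ is bounded in $L^2_{\tau,x}$, Lemma 3.3 yields
$$\Big|\iint\varphi_1V\cdot\nabla y\Big|\lesssim\eta+\nu^{1/2}\eta^{-m}\lesssim\nu^\kappa,\qquad\text{for }\eta=\nu^\kappa,\quad\kappa=\frac1{2m+2}.$$

**Step 3. Conclusion.** Lemma 3.1, Proposition 3.5, (3.11) and Step 2 give
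$$\mathbf d(\tau)\lesssim\mathcal H(\tau)\lesssim\delta+\int_0^\tau\Lambda(s)\,\mathbf d(s)\,ds .$$
Since $\Lambda$ is integrable, Gronwall's lemma gives $\mathbf d\le C\delta$. For small $\delta_1$ this is less than $\delta_*/2$, so the maximal interval is all of $[0,\tau_0]$. The bound on $\beta'-W$ follows from (3.11). ∎

### 3.5. Proof of Corollary 1.3

The first two limits follow from Theorems 1.1 and 1.2. For the third, we must rule out mass in a thin wake along $\partial H$.

Apply (3.10) to the convex function $j$ with $j(0)=j'(0)=0$ and $j''(w)=(w+\nu^2)^{-1}$. This gives
$$\int_0^{\tau_0}\!\!\int\frac{|\nabla\omega|^2}{\omega+\nu^2}\le\int j(\Omega_L)\lesssim\ell(\nu).$$
The function $q=\sqrt{\omega+\nu^2}-\nu$ vanishes on $\partial H$, and $\omega\lesssim q^2+\nu^2$.

Testing (3.10) with $e^{\pm x_1}$ shows that the mass in $\{|x_1|>C/\nu\}$ is $O(e^{-1/\nu})$, for a suitable $C$. Poincaré's inequality for $q$ in the strip $\{x_2<\eta\}$ then gives
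$$\int_0^{\tau_0}\!\!\int_{\{x_2<\eta\}}\omega\lesssim\eta^2\ell(\nu)+\nu\qquad(0<\eta<1).$$
By Theorem 1.2, $\int_{\{x_2>\eta\}}|h|\lesssim\eta^{-1}\nu^{\kappa/2}$. Taking $\eta=\nu^{\kappa/4}$, we obtain $\int_0^{\tau_0}\|h\|_1\,d\tau\to0$. The function $\tau\mapsto\int\omega$ is nonincreasing and $\Gamma$ is continuous. Hence $\int\omega(\tau)\to\Gamma(\tau)$ for every $\tau\in(0,\tau_0)$.

By (1.4), $\Gamma'(0)=-c_L^2\Gamma(0)$. For the heat equation, the initial slope is
$$-\int_{\partial H}\partial_2\Omega_L=-c_L^2\Big(\Gamma(0)-\int_\Sigma|U|\,dl\Big).$$
Since $|U|=2\sin\vartheta$ on the unit semicircle, the last integral equals $4$. ∎
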